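\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tZ}{\widetilde{\mathbb Z}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\iHom}{\underline{\mathrm{Hom}}_\bullet}
\newcommand{\cT}{\mathcal T}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\Lab}{L^{\mathrm{ab}}}
\newcommand{\qf}{\mathrm{qf}}
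\newcommand{\fin}{\mathrm{fin}}

\begin{document}

\title[Framed correspondences and finite $\PP^1$-loop spaces]{Framed correspondences and finite $\PP^1$-loop spaces in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over a field of characteristic zero the framed correspondences of level $n$ form a model of $\Omega^n_{\PP^1}\Sigma^n_{\PP^1}Y$, for every $n\geq 1$ and every $\A^1$-connected motivic space $Y$. This is an unstable form of the theorem of G.~Garkusha and I.~Panin, and a motivic counterpart of the approximation theorem of J.~P.~May and G.~Segal. It gives geometric models for the finite loop spaces of motivic spheres. The same proof describes spaces of maps out of any smooth proper variety in terms of finite framed subschemes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Framed correspondences and the approximation theorem}
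A framed correspondence of level $n$ from $U$ to $X$, as defined by V.~Voevodsky \cite{Voe}, is a closed subset $Z\subset\A^n_U$ finite over $U$, together with $n$ equations for $Z$ and a morphism to $X$, both given on an \'etale neighbourhood of $Z$. Voevodsky showed that the sheaf $\Fr_n(-,X)$ of such data is the internal Hom of pointed Nisnevich sheaves
\[
\iHom(\PP^{\wedge n},T^n\wedge X_+),\qquad \PP^{\wedge n}=(\PP^1,\infty)^{\wedge n},\quad T^n=\A^n/(\A^n-0).
\]
One can replace $X_+$ by any pointed motivic space $Y$ (Definition \ref{def:Fr}), and there is a canonical map to the derived loop space,
\begin{equation}\label{eq:alpha}
\alpha\colon \Fr_n(-,Y)\to\Omega^n_{\PP^1}\Sigma^n_{\PP^1}Y .
\end{equation}

G.~Garkusha and I.~Panin \cite{GP} proved that for connected $Y$ the maps \eqref{eq:alpha} become an equivalence in the colimit over $n$. Their theory of framed motives underlies the recognition principle for infinite $\PP^1$-loop spaces \cite{EHKSY}. It also underlies the geometric proofs of Morel's theorem on the zeroth stable homotopy groups by A.~Neshitov \cite{Nes} and by A.~Druzhinin and J.~I.~Kylling \cite{DK}. The colimit is built into this theory. It provides the category of correspondences to which the strict homotopy invariance theorem \cite{GPhi} and the cancellation theorem \cite{AGP} apply.

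In topology no colimit is needed. By theorems of J.~P.~May \cite{May} and G.~Segal \cite{Seg}, the configurations of points of $\mathbb R^n$ with labels in a connected space $Y$ form a model of $\Omega^n\Sigma^nY$ for each $n$. We prove the motivic statement. Write $L$ for motivic localisation.

\begin{theorem}\label{th:main}
Let $k$ be a field of characteristic zero, let $n\geq1$, and let $Y$ be a pointed $\A^1$-connected motivic space over $k$. Then \eqref{eq:alpha} is a motivic equivalence.
\end{theorem}

For spheres and their products with smooth schemes, the result can be stated without any auxiliary definition.

\begin{theorem}\label{th:spheres}
Let $k$ be a field of characteristic zero, let $X$ be a smooth $k$-scheme, and let $N>n\geq 1$. Then the canonical map
\[
L\,\iHom(\PP^{\wedge n},T^N\wedge X_+)\to\Omega^n_{\PP^1}L(T^N\wedge X_+)
\]
is an equivalence.
\end{theorem}

Thus the unstable homotopy sheaf $\pi^{\A^1}_{i+2n,n}(T^N)$ is the $i$-th $\A^1$-homotopy sheaf of the moduli of finite subsets of $\A^n$ equipped with $N$ local equations. Theorem \ref{th:main} is a special case of Theorem \ref{th:general}, in which $\PP^{\wedge n}$ is replaced by any smooth proper variety modulo a normal crossing divisor. That theorem corresponds to D.~McDuff's description of spaces of sections over a manifold \cite{McD}.

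The hypotheses on the base field are distributed as follows:
\begin{itemize}
\item Section \ref{sect:coeff} holds over any field;
\item Sections \ref{sect:blowup}--\ref{sect:proof} are written in characteristic zero;
\item Section \ref{sect:moving} holds over any infinite field.
\end{itemize}

\subsection{Ingredients of the proof}
Framed correspondences are obtained by taking $\PP^1$-loops before motivic localisation, so the problem is to interchange these two operations. We use neither the cancellation theorem nor the strict homotopy invariance of framed presheaves.

\smallskip
1. ({\bf coefficients}) In Section \ref{sect:coeff} we define framed correspondences with coefficients in a functor $\Theta$ on pointed sets. Over a henselian local base they form a restricted product, indexed by the closed points of the special fibre. Hence the construction is exact in $\Theta$.

\smallskip
2. For abelian coefficients, loops commute with localisation provided that they are computed by Nisnevich cohomology. Two steps replace this cohomology by framed correspondences (Theorem \ref{th:linear}).

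2.1. ({\bf moving lemma}) Up to $\A^1$-homotopy, the local equations can be chosen so that their zero sets are quasi-finite over the base. The argument is of the same kind as A.~Suslin's generic equidimensionality theorem \cite{Sus}.

2.2. ({\bf descent along blow-ups}) The closure of a quasi-finite set need not be finite, and this produces higher cohomology. The closure becomes finite after blowing up the base, so the extra cohomology is killed by $\A^1$-localisation. Flattening is used in this way by E.~Friedlander and Voevodsky \cite{FV}.

\smallskip
3. The passage to spaces also takes two steps.

3.1. ({\bf lower central series}) We filter the Kan loop group of $T^n\wedge Y$ by its lower central series. The nilpotent quotients are covered by the abelian case. On the side of loop spaces, the tower converges by a theorem of E.~Curtis \cite{Cur}.

3.2. ({\bf connectivity}) Convergence on the side of framed correspondences is proved in Section \ref{sect:conn}. We kill commutators by moving two supports apart. We then filter homology by the number of points of the support, much as in G.~Arone's tower for mapping spaces \cite{Aro}.

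\subsection{Positive characteristic and disconnected spaces}
Resolution of singularities enters only in Section \ref{sect:blowup}. The theorems therefore hold over any infinite perfect field over which ideals on smooth varieties can be principalised by blow-ups in smooth centres. We do not know how to remove this condition.

The connectedness of $Y$ cannot be dropped. For $Y=S^0$, framed correspondences have non-negative degree, while $\PP^{\wedge n}$ has motivic self-maps of negative degree. We do not prove a group completion theorem in this case. However, Theorem \ref{th:linear} needs no connectedness, and Theorem \ref{th:main} applies to $S^1\wedge Y$ for every $Y$. Unlike in the stable theory, we do not show that the Suslin construction alone computes $L\Fr_n(-,Y)$.

\subsection{Other work on $\PP^1$-loop spaces}
C.~Cazanave \cite{Caz} showed that $[\PP^1,\PP^1]$ is the group completion of the monoid of naive homotopy classes of pointed rational functions. T.~Bachmann \cite{Bac} identified the $\Gm$-loop space of a split reductive group with its affine Grassmannian. A.~Asok, Bachmann and M.~Hopkins \cite{ABH} proved a Freudenthal theorem, which compares finite and infinite $\PP^1$-loop spaces in a range. Starting from the affine Grassmannian, Bachmann and Hopkins \cite{BH} recently computed the motivic homology of the $\PP^1$-loop spaces of certain cellular spaces in positive characteristic. Quasi-finite framed correspondences occur in the work of Garkusha, Neshitov and Panin \cite{GNP}, and Lemma \ref{lm:cone} is a fixed-level relative of a comparison made there.

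We are not aware of an earlier geometric model of $\Omega^n_{\PP^1}\Sigma^n_{\PP^1}Y$ for finite $n$ and general $Y$, even for $n=1$.

\subsection{Notation and conventions}
We write $\Sm_k$ for the category of smooth separated $k$-schemes of finite type. A \emph{space} is a pointed simplicial presheaf on $\Sm_k$. Presheaves are evaluated on essentially smooth schemes by taking colimits. Sheaves and cohomology refer to the Nisnevich topology, and a \emph{local equivalence} is a weak equivalence on stalks. Complexes of abelian presheaves are graded homologically, and we use the Dold--Kan correspondence without comment. A space or complex is \emph{$r$-connective} if its homotopy sheaves vanish in degrees less than $r$. We write $\tZ$ for the reduced free abelian group, and $Z(\varphi)$ for the zero scheme of a tuple of functions.

For a presheaf $P$ put $P^X=P(X\times-)$, and let $\Sing P$ be the realisation of $P^{\Delta^\bullet}$. We write $\Lab$ for the motivic localisation of complexes. Since $\Sing$ preserves Nisnevich descent for complexes, $\Lab K=\Sing R\Gamma(-,K)$. In particular $\Lab$ commutes with homotopy colimits.

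We use the following results of F.~Morel, valid over a perfect field. See also \cite{Bac2} for their foundations.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} The functors $L$ and $\Lab$ preserve $r$-connective objects \cite[Theorems 6.22, 6.38]{Mor}.
\item\label{M2} An $\A^1$-local space or complex is $r$-connective if its sections over all finitely generated extensions of $k$ are. If $X$ is a connected $\A^1$-local space, then its Postnikov truncations are $\A^1$-local, and a section of $\pi_1X$ over a connected smooth scheme is determined by its generic value. See \cite[Section 6.1]{Mor} and \cite[Lemma 6.1.3]{Mor05}.
\item\label{M3} The functor $L$ preserves homotopy fibre sequences with $2$-connective base \cite[Theorem 6.53]{Mor}, \cite[Theorem 2.3.3]{AWW}.
\item\label{M4} If $K$ is a $1$-connective simplicial abelian presheaf, then $LK\simeq\Lab K$. If $LX$ is $2$-connective and $\Lab\tZ X$ is $r$-connective, then $LX$ is $r$-connective \cite[Sections 6.2, 6.3]{Mor}.
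\end{enumerate}

From now on $W$ is a smooth proper $k$-scheme of pure dimension $n\geq1$, and $D=D_1\cup\dots\cup D_s$ is a strict normal crossing divisor on $W$, possibly empty. Put $W^\circ=W-D$ and $D_I=\bigcap_{i\in I}D_i$, with $D_\emptyset=W$. For an $\A^1$-local space or complex $X$, let $\Omega_WX$ be the derived object of pointed maps from $W/D$ to $X$. It is the total homotopy fibre of the cube $(X^{D_I})_I$. The \emph{main example} is $W=(\PP^1)^n$ with $W^\circ=\A^n$, where $\Omega_W=\Omega^n_{\PP^1}$.

\begin{lemma}\label{lm:dim}
Let $X$ be a $c$-connective $\A^1$-local space or complex over a perfect field, with $c\geq n$. Then $\Omega_WX$ is $(c-n)$-connective.
\end{lemma}
\begin{proof}
Let $F/k$ be finitely generated. The Nisnevich homotopy dimension of $(D_I)_F$ is at most $n-|I|$, so $X((D_I)_F)$ is $(c-n+|I|)$-connective. Hence the total fibre is $(c-n)$-connective. Apply \ref{M2}.
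\end{proof}

\section{Framed correspondences with coefficients}\label{sect:coeff}

This section defines framed correspondences on $W$ with general coefficients and computes their stalks.

Let $\cR$ be the category of pairs $(U,V)$ of objects of $\Sm_k$ equipped with an \'etale morphism $V\to W\times U$. A morphism $(U',V')\to(U,V)$ consists of $U'\to U$ and a morphism $V'\to V$ over $W\times U$. For fixed $U$, a presheaf on $\cR$ restricts to the small Nisnevich site of $W\times U$. The symbols $\Gamma(W\times U,-)$ and $R\Gamma(W\times U,-)$ always refer to the associated sheaf on that site.

\begin{definition}
For $V\in\Sm_k$, let $\cT(V)$ be the pointed set obtained from $\cO(V)^n$ by collapsing the tuples $\varphi$ with $Z(\varphi)=\emptyset$. The sheaf associated with $\cT$ is $T^n$. We define three pointed presheaves on $\cR$,
\[
\cT^{\fin}\subset\cT^{\qf}\subset\cT^\circ .
\]
All three are trivial on $(U,V)$ unless $V$ maps into $W^\circ\times U$. If it does, then
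\begin{itemize}
\item $\cT^\circ(U,V)=\cT(V)$;
\item $\cT^{\qf}(U,V)$ consists of the $\varphi$ such that $Z(\varphi)$ is quasi-finite over $U$;
\item $\cT^{\fin}(U,V)$ consists of the $\varphi$ such that $Z(\varphi)$ maps into a closed subscheme of $W\times U$ that is finite over $U$.
\end{itemize}
\end{definition}

\begin{definition}\label{def:Fr}
A \emph{coefficient system} is a functor $\Theta$ from pointed sets to spaces that commutes with filtered colimits and satisfies $\Theta(*)=*$. Coefficient systems of groups, and abelian coefficient systems, take values in presheaves of simplicial groups, respectively simplicial abelian groups.

For a pointed presheaf $P$ on $\Sm_k$ put $\Theta[P](V)=\Theta(P(V))(V)$. For a pointed presheaf $P$ on $\cR$ put $\Theta[P](U,V)=\Theta(P(U,V))(V)$. If $P$ is simplicial, we take the diagonal.

Let $\Fr(\Theta)$ be the simplicial sheaf on $\Sm_k$ associated with
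\[
U\mapsto\Gamma(W\times U,\Theta[\cT^{\fin}]),
\]
where sections are taken in each simplicial degree. For a space $Y$, we write $\Fr_W(-,Y)$ for $\Fr(S\mapsto S\wedge Y)$. In the main example we write $\Fr_n(-,Y)$.
\end{definition}

A coefficient system is the same as a presheaf of $\Gamma$-spaces. In particular, when applied degreewise it preserves weak equivalences of pointed simplicial sets \cite[Proposition 4.9]{BF}.

A section of $\Theta[\cT^{\fin}]$ on $W\times U$ gives a section of the sheaf associated with $\Theta[\cT]$, and that section is trivial on $D\times U$. We obtain a map, natural in $\Theta$,
\begin{equation}\label{eq:alphaTheta}
\alpha_\Theta\colon L\Fr(\Theta)\to\Omega_WL\Theta[\cT].
\end{equation}

\begin{lemma}\label{lm:stalk}
Let $U$ be the henselisation of a smooth scheme at a point $u$. For a closed point $x$ of $W^\circ_u$, let $R_x$ be the henselian local ring of $W\times U$ at $x$. Let $\cT_x$ consist of a base point and of those $\varphi\in R_x^n$ for which $x$ is an isolated point of the fibre $Z(\varphi)_u$. Put $\Theta_x=\Theta(\cT_x)(R_x)$. Then
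\[
\Fr(\Theta)(U)={\prod_x}'\,\Theta_x ,
\]
where the restricted product is the union of the finite subproducts. If $\Theta$ is abelian and discrete, then $H^i(W\times U,\Theta[\cT^{\fin}])=0$ for $i>0$.
\end{lemma}
\begin{proof}
For $Z\subset W\times U$ closed and finite over $U$, let $\cT_Z\subset\cT^{\fin}$ consist of the $\varphi$ whose zero set maps into $Z$. Then $\Theta[\cT^{\fin}]$ is the filtered colimit of the $\Theta[\cT_Z]$. The sheaf associated with $\Theta[\cT_Z]$ is trivial outside $Z$, so it is a direct image from $Z$. The scheme $Z$ is a finite disjoint union of henselian local schemes. Hence this sheaf has no higher cohomology, and its set of sections is the product of its stalks at the closed points of $Z$. Sections and cohomology commute with filtered colimits.

It remains to find the stalks of $\cT^{\fin}$ at closed points of $W_u$. At points of $D_u$ they are trivial. At $x\in W^\circ_u$ the stalk is $\cT_x$, because $Z(\varphi)\subset\Spec R_x$ is finite over $U$ when $x$ is isolated in its fibre.
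\end{proof}

\begin{corollary}\label{cor:exact}
The functor $\Fr$ commutes with finite products. On stalks it preserves weak equivalences, homotopy fibre sequences, short exact sequences of groups, and $r$-connective objects. \qed
\end{corollary}

\begin{example}\label{ex:classical}
Consider the main example. Over a henselian local scheme, a framed correspondence is a finite family of germs $(\varphi,g)$ at distinct closed points of the special fibre. By Lemma \ref{lm:stalk}, $\Fr_n(-,X_+)$ is therefore Voevodsky's sheaf $\Fr_n(-,X)$. Likewise $\Fr_n(-,S^1\wedge X_+)$ is the simplicial sheaf $\Fr_n(-,X\otimes S^1)$ of \cite{GP}. For $A(S)=\tZ(S\wedge X_+)$, the sheaf $\Fr(A)$ is associated with the presheaf $\Z F_n(-,X)$ of linear framed correspondences of level $n$.
\end{example}

\begin{lemma}\label{lm:invariance}
The functors $P\mapsto\Theta[P]$ and $Y\mapsto\Fr_W(-,Y)$ preserve motivic equivalences of spaces.
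\end{lemma}
\begin{proof}
Let $\Phi$ be either functor. It is computed degreewise and commutes with filtered colimits. It preserves local equivalences: in the first case because a $\Gamma$-space preserves weak equivalences, in the second by Lemma \ref{lm:stalk}.

There are natural maps $\Phi(P^{\A^1})\to\Phi(P)^{\A^1}$, so $\Phi$ preserves $\A^1$-homotopies. Each map $P\to P^{\Delta^m}$ is an $\A^1$-homotopy equivalence. Hence $\Phi(P)\to\Phi(\Sing P)$ is a motivic equivalence. The map $P\to LP$ is a transfinite composite of maps of the form $P'\to\Sing P'$ and of local equivalences \cite[Section 2.3]{MV}, so $\Phi(P)\to\Phi(LP)$ is a motivic equivalence. Finally, $L$ turns motivic equivalences into local ones.
\end{proof}

\section{Descent along blow-ups}\label{sect:blowup}

Here we collect the two consequences of resolution of singularities that we need. A \emph{modification} of a connected smooth scheme is a composite of blow-ups in smooth nowhere dense centres. By Hironaka's theorem \cite{Hir}, every proper birational morphism onto a connected smooth scheme is dominated by a modification.

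\begin{lemma}\label{lm:flatten}
Let $U\in\Sm_k$ be connected, and let $Z\to W\times U$ be a morphism of finite type such that $Z$ is quasi-finite over $U$. Then there is a modification $\widetilde U\to U$ such that $Z\times_U\widetilde U$ maps into a closed subscheme of $W\times\widetilde U$ that is finite over $\widetilde U$.
\end{lemma}
\begin{proof}
Call a $U$-scheme $U'$ \emph{good} if the closure of the image of $Z\times_UU'$ in $W\times U'$ has finite fibres over $U'$. This property is Zariski local on $U'$ and passes to schemes over $U'$. Since $W$ is proper, we only need a good modification.

Let $O\subset k(U)$ be a valuation ring centred on $U$. It has finite rank, so $Z_O$ has finitely many points. Let $z$ be one of them, lying over the prime $\mathfrak p$. The closure of its image in $W_O$ is an integral scheme of finite type that dominates the valuation ring $O/\mathfrak p$ and has a finite generic fibre. All its fibres are then finite \cite[Lemme 14.3.10]{EGA}. So $\Spec O$ is good.

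The scheme $W_O$ has finitely many fibres, and they are noetherian. Hence the closure of the image of $Z_O$ lies in a finitely presented closed subscheme with the same fibres. The ring $O$ is the filtered union of the local rings of its centres on the blow-ups of $U$. By the limit theorems of \cite[Section 8]{EGA}, the centre of $O$ has a good open neighbourhood on some blow-up.

The Riemann--Zariski space of $U$ is quasi-compact, so finitely many such neighbourhoods account for all $O$. A blow-up dominating the corresponding blow-ups is good, and so is any modification dominating it.
\end{proof}

\begin{definition}
A presheaf of abelian groups is \emph{negligible} if each of its sections over a connected smooth scheme vanishes on some modification.
\end{definition}

The next result is the version without transfers of a theorem of Voevodsky \cite[Theorem 13.25]{MVW}. We include the proof, which follows his.

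\begin{theorem}\label{th:negligible}
If $\cF$ is negligible, then $\Lab\cF=0$.
\end{theorem}
\begin{proof}
We may restrict all presheaves to connected schemes. Subobjects and quotients of negligible presheaves are negligible.

Let $p\colon\widetilde U\to U$ be a single blow-up, with smooth centre $C$ and exceptional divisor $E$. Let $Q_p$ be the cokernel of $\Z[\widetilde U]\to\Z[U]$. A morphism $X\to U$ from a connected smooth scheme lifts to $\widetilde U$ at the generic point, hence on a modification of $X$. So $Q_p$ is negligible.

If $X$ is an essentially smooth local scheme, then $E(X)\to C(X)$ is surjective and $\widetilde U(X)-E(X)\to U(X)-C(X)$ is injective. Hence the sequence
\[
0\to\Z[E]\to\Z[\widetilde U]\oplus\Z[C]\to\Z[U]\to Q_p\to0
\]
is exact on stalks. The blow-up square is motivically cocartesian after one suspension \cite[Section 3, Remark 2.30]{MV}. Therefore $\Lab Q_p=0$.

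We show by induction on $r$ that $\Lab\cF$ is $r$-connective for all negligible $\cF$. The case $r=0$ is \ref{M1}. Assume the claim for $r$. For a quotient $Q_p/\cF'$, the complex $\Lab(Q_p/\cF')\simeq\Lab\cF'[1]$ is $(r+1)$-connective.

A nonzero negligible presheaf has a nonzero section that is killed by a single blow-up, so it contains a nonzero quotient of some $Q_p$. Applying this repeatedly, we see that every negligible presheaf has a transfinite filtration whose graded pieces are such quotients. This proves the claim for $r+1$.
\end{proof}

\section{Linear framed correspondences of a fixed level}\label{sect:linear}

We now treat abelian coefficients. No connectivity hypothesis is needed.

\begin{theorem}\label{th:linear}
For every abelian coefficient system $A$, the canonical map
\[
\Lab\Fr(A)\to\Omega_W\Lab A[\cT]
\]
is an equivalence.
\end{theorem}

For a complex of presheaves $K$ on $\cR$, put
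\[
\Pi K=\Lab\bigl(U\mapsto R\Gamma(W\times U,K)\bigr).
\]
This functor commutes with homotopy colimits. It depends only on the values of $K$ on pairs $(U,V)$ with $V$ affine.

\begin{proof}[Proof of Theorem \ref{th:linear}]
Both sides commute with geometric realisations in $A$, so we may assume that $A$ is discrete. The map factors as
\[
\Lab\Fr(A)\to\Pi A[\cT^{\fin}]\to\Pi A[\cT^{\qf}]\to\Pi A[\cT^\circ]\to\Omega_W\Lab A[\cT].
\]
The first arrow is an equivalence by Lemma \ref{lm:stalk}. The other three are equivalences by Lemmas \ref{lm:finqf}, \ref{lm:qfall} and \ref{lm:boundary}.
\end{proof}

\begin{lemma}\label{lm:finqf}
The map $\Pi A[\cT^{\fin}]\to\Pi A[\cT^{\qf}]$ is an equivalence.
\end{lemma}
\begin{proof}
Injections of pointed sets split, so $A[\cT^{\fin}]\to A[\cT^{\qf}]$ is injective. Let $Q$ be the quotient. We claim that each presheaf $U\mapsto H^i(W\times U,Q)$ is negligible.

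Cohomology commutes with filtered colimits. So a class $c\in H^i(W\times U,Q)$ comes from a subpresheaf $Q_0$, on the small site of $W\times U$, generated by finitely many sections. Since $A$ commutes with filtered colimits, these sections involve only finitely many elements $\varphi_\nu\in\cT^{\qf}(U,V_\nu)$.

Apply Lemma \ref{lm:flatten} to $\coprod_\nu Z(\varphi_\nu)$. Over the resulting modification $\widetilde U$, every $\varphi_\nu$ lies in $\cT^{\fin}$. The pullback to $\widetilde U$ therefore kills $Q_0$, and hence kills $c$. This proves the claim.

By Theorem \ref{th:negligible}, $\Lab$ kills every bounded truncation of $R\Gamma(W\times-,Q)$. This complex is the colimit of its truncations, so $\Pi Q=0$.
\end{proof}

\begin{lemma}\label{lm:qfall}
The map $\Pi A[\cT^{\qf}]\to\Pi A[\cT^\circ]$ is an equivalence.
\end{lemma}
\begin{proof}
For a presheaf $P$ on $\cR$ put $P^X(U,V)=P(U\times X,V\times X)$. This defines $\A^1$-homotopies and $\Sing$ on $\cR$. There are natural maps
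\[
A[P^{\A^1}]\to A[P]^{\A^1},\qquad R\Gamma(W\times U,K^{\A^1})\to R\Gamma(W\times U\times\A^1,K).
\]
So $P\mapsto\Pi A[P]$ takes $\A^1$-homotopic maps to homotopic maps. It therefore inverts every $P\to P^{\Delta^m}$, and hence inverts $P\to\Sing P$.

By Lemma \ref{lm:move}, $\Sing\cT^{\qf}\to\Sing\cT^\circ$ is a weak equivalence on all pairs $(U,V)$ with $V$ affine. The same is then true after applying $A[-]$, and the claim follows.
\end{proof}

\begin{lemma}\label{lm:boundary}
The map $\Pi A[\cT^\circ]\to\Omega_W\Lab A[\cT]$ is an equivalence.
\end{lemma}
\begin{proof}
We use the gluing theorem of Morel and Voevodsky \cite[Section 3, Theorem 2.21]{MV}, in its form for complexes \cite[Section 4.5.3]{Ayo}. It says that for a closed immersion $i$ with open complement $j$, the sequence $j_\sharp j^*\to\mathrm{id}\to i_*i^*$ is a cofibre sequence in the effective $\A^1$-derived category.

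Put $K=A[\cT]$. For a smooth scheme $X$, let $K_X$ be the restriction of $K$ to $\Sm_X$; it is the pullback of $K$ to $X$. Let $j\colon W^\circ\to W$ and $i_I\colon D_I\to W$ be the inclusions. Applying the gluing theorem to $D_1,\dots,D_s$ in turn, we identify $j_\sharp j^*K_W$ with the total fibre of the cube $(i_{I*}K_{D_I})_I$.

The presheaf $j_\sharp j^*K_W$ has value $K(V)$ if $V$ lies over $W^\circ$, and value $0$ otherwise. So its restriction to $\cR$ is $A[\cT^\circ]$, and the value of its motivic localisation on $W\times U$ is $\Pi A[\cT^\circ](U)$. The value of the total fibre on $W\times U$ is $\Omega_W\Lab K(U)$.
\end{proof}

In particular, the description of Milnor--Witt $K$-theory in \cite{Nes,DK} holds at every positive level, once the Suslin complex is replaced by $\Lab$.

\begin{corollary}
For $n\geq1$ and $q\geq 0$ there is an isomorphism
$H_0\Lab\Z F_n(-,\Gm^{\wedge q})\cong\mathbf K^{\mathrm{MW}}_q$.
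\end{corollary}
\begin{proof}
By Example \ref{ex:classical} and Theorem \ref{th:linear}, the complex on the left is $\Omega^n_{\Gm}\Lab\tZ(\Gm^{\wedge(n+q)})$. By Morel's computation \cite[Theorems 3.37, 6.13]{Mor}, its zeroth homology is the contraction $(\mathbf K^{\mathrm{MW}}_{n+q})_{-n}=\mathbf K^{\mathrm{MW}}_q$.
\end{proof}

\section{Connectivity theorem}\label{sect:conn}

In this section $Y$ is a \emph{reduced} space, that is, $Y_0=*$. Let $G$ be the coefficient system that sends a pointed set $S$ to the Kan loop group of $S\wedge Y$. In degree $m$ this is the free group on the pointed set $S\wedge(Y_{m+1}/s_0Y_m)$. Write $B$ for the classifying complex of a simplicial group. There is a natural weak equivalence $S\wedge Y\to BG(S)$.

Let $G=\gamma_1\supset\gamma_2\supset\cdots$ be the lower central series. Each $\gamma_j$ is a coefficient system of groups. Since $B$ is built from finite products, it commutes with $\Fr$.

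\begin{theorem}\label{th:conn}
For every $r$ and all sufficiently large $j$, the spaces $L(B\gamma_j)[\cT]$ and $L\Fr(B\gamma_j)$ are $r$-connective.
\end{theorem}
\begin{proof}
The presheaf $\cT$ is motivically equivalent to $P=S^n\wedge\Gm^{\wedge n}$. By Lemma \ref{lm:invariance}, $(B\gamma_j)[\cT]$ is motivically equivalent to $(B\gamma_j)[P]$. The sections of $G[P]$ are free simplicial groups. They are connected, because their classifying spaces are the sections of $P\wedge Y$, which are simply connected.

Curtis's theorem \cite{Cur} states that the $j$-th term of the lower central series of a connected free simplicial group is $c(j)$-connective, where $c(j)$ depends only on $j$ and tends to infinity. Hence $(B\gamma_j)[P]$ is $(n+r)$-connective for large $j$.

By \ref{M1}, both $L(B\gamma_j)[\cT]$ and $\Lab\tZ(B\gamma_j)[\cT]$ are then $(n+r)$-connective. The space $L\Fr(B\gamma_j)$ is $2$-connective by Lemma \ref{lm:pi1}, and $\Lab\tZ\Fr(B\gamma_j)$ is $r$-connective by Lemma \ref{lm:homology}. We conclude by \ref{M4}.
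\end{proof}

\begin{lemma}\label{lm:pi1}
For $j\geq2$ the space $L\Fr(B\gamma_j)$ is $2$-connective.
\end{lemma}
\begin{proof}
Put $N=\Fr(\gamma_j)$ and $\pi=\pi_1LBN$. The space $LBN$ is connected by \ref{M1}, and $B\pi$ is $\A^1$-local by \ref{M2}. So it suffices to prove that the homomorphism $N_0\to\pi$ is trivial. By \ref{M2} we may check this over a finitely generated field $F$.

By Lemma \ref{lm:stalk}, the group $N_0(F)$ is generated by commutators $[a,b]$ supported at a single closed point $x$ of $W^\circ_F$. Here $a$ and $b$ belong to the free group on $\cT_x\wedge Y_1(R_x)$, and $a$ lies in the $(j-1)$-th term of its lower central series.

Let $U$ be the henselisation of $\Spec F[\lambda]$ at $\lambda=0$. Pull $a$ and $b$ back to the henselian local ring of $W\times U$ at $(x,0)$. In each letter $(\varphi,y)$ of $b$, replace $\varphi_1$ by $\varphi_1+\lambda$. This does not change the special fibre. By Lemma \ref{lm:stalk} we obtain sections $a'$ of $\Fr(\gamma_{j-1})_0$ and $b'$ of $\Fr(G)_0$ over $U$. The commutator $[a',b']\in N_0(U)$ specialises to $[a,b]$.

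The section $a'$ is supported on $x\times U$. The support of $b'$ meets $x\times U$ only over $\lambda=0$. So $[a',b']$ is trivial at the generic point of $U$. By \ref{M2} its image in $\pi(U)$ is trivial, and hence so is the image of $[a,b]$ in $\pi(F)$.
\end{proof}

To control homology we need sheaves of configurations of distinct points. For abelian coefficient systems $A$ and $A'$, the tensor product of sections gives a map
\[
\mu\colon\Fr(A)\otimes\Fr(A')\to\Fr(A\otimes A').
\]
On stalks, $\mu$ is the projection of $\bigoplus_{x,x'}A_x\otimes A'_{x'}$ onto the terms with $x=x'$.

\begin{definition}
Let $C(A_1,\dots,A_q)\subset\Fr(A_1)\otimes\dots\otimes\Fr(A_q)$ be the intersection of the kernels of $\mu$, applied to all pairs of factors. Its stalks are
\[
\bigoplus_{x_1,\dots,x_q\ \text{distinct}}(A_1)_{x_1}\otimes\dots\otimes(A_q)_{x_q}.
\]
\end{definition}

\begin{lemma}\label{lm:conf}
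Let $A_1,\dots,A_q$ be degreewise torsion-free, and suppose that $\Lab A_i[\cT]$ is $(n+r_i)$-connective, with $r_i\geq0$. Then $\Lab C(A_1,\dots,A_q)$ is $(r_1+\dots+r_q)$-connective.
\end{lemma}
\begin{proof}
For $q=1$ this follows from Theorem \ref{th:linear} and Lemma \ref{lm:dim}. For $q>1$, inspection of stalks gives an exact sequence
\[
0\to C(A_1,\dots,A_q)\to C(A_1,\dots,A_{q-1})\otimes\Fr(A_q)\to\bigoplus_{i<q}C(A_1,\dots,A_i\otimes A_q,\dots,A_{q-1})\to0 .
\]
All tensor products here are derived ones, since the factors are torsion-free. We have $\Lab(K\otimes K')\simeq\Lab(\Lab K\otimes\Lab K')$, so by \ref{M1} the connectivities of localisations add under tensor products.

Put $r=\sum r_i$. By induction, the localisation of the middle term is $r$-connective. The complex $\Lab(A_i\otimes A_q)[\cT]$ is $(2n+r_i+r_q)$-connective. So, again by induction, the localisation of the right term is $(r+n)$-connective. Since $n\geq1$, the localisation of the left term is $r$-connective.
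\end{proof}

\begin{lemma}\label{lm:homology}
Let $\Theta$ be a coefficient system with connected values, and let $r\geq1$. If $\Lab\tZ\Theta[\cT]$ is $(n+r)$-connective, then $\Lab\tZ\Fr(\Theta)$ is $r$-connective.
\end{lemma}
\begin{proof}
Put $A=\tZ\Theta$. The map $\Theta\to A$ induces $e\colon\Fr(\Theta)\to\Fr(A)$. For $q\geq1$ define a homomorphism of simplicial abelian sheaves
\[
e_q\colon\tZ\Fr(\Theta)\to\Fr(A)^{\otimes q},\qquad [p]\mapsto e(p)^{\otimes q}.
\]
Let $K_q$ be the intersection of the kernels of $e_1,\dots,e_{q-1}$, so that $K_1=\tZ\Fr(\Theta)$.

We compute these sheaves on a stalk, in a fixed simplicial degree. By Lemma \ref{lm:stalk},
\[
\tZ\Fr(\Theta)=\bigoplus_{I}\ \bigotimes_{x\in I}A_x ,
\]
where $I$ runs over the nonempty finite sets of closed points. The summand indexed by $I$ is spanned by the elements $\prod_{x\in I}([p_x]-[*])$ with $p_x\in\Theta_x$. By inclusion and exclusion, $e_q$ sends such an element to
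\[
\sum_{\sigma}p_{\sigma(1)}\otimes\dots\otimes p_{\sigma(q)},
\]
the sum being over all surjections $\sigma\colon\{1,\dots,q\}\to I$.

Thus $e_q$ kills the summands with $|I|>q$. It maps the sum of the summands with $|I|=q$ isomorphically onto the $\Sigma_q$-invariants of $C_q=C(A,\dots,A)$, where $A$ occurs $q$ times. By induction on $q$, the stalk of $K_q$ is the sum of the summands with $|I|\geq q$, and
\[
K_q/K_{q+1}\cong C_q^{\Sigma_q}.
\]

The group $\Sigma_q$ acts freely on tuples of distinct points, so the stalks of $C_q$ are induced modules. The norm therefore identifies $C_q^{\Sigma_q}$ with the homotopy orbits of $\Sigma_q$ on $C_q$. By Lemma \ref{lm:conf}, $\Lab(K_q/K_{q+1})$ is $qr$-connective.

Finally, each simplicial abelian group $A_x$ is $1$-connective and degreewise free. Hence $K_r$ is $r$-connective, and so is $\Lab K_r$ by \ref{M1}. The finite filtration $K_1\supset\dots\supset K_r$ now gives the result.
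\end{proof}

\section{Proof of the equivalence $\Fr_n(-,Y)\simeq\Omega^n_{\PP^1}\Sigma^n_{\PP^1}Y$}\label{sect:proof}

We combine the two preceding sections. Theorem \ref{th:main} is the case $W=(\PP^1)^n$, $W^\circ=\A^n$ of the following result.

\begin{theorem}\label{th:general}
Let $k$ be a field of characteristic zero. Let $W$ be a smooth proper $k$-scheme of pure dimension $n\geq1$, and let $D\subset W$ be a strict normal crossing divisor. For every $\A^1$-connected space $Y$, the map
\[
L\Fr_W(-,Y)\to\Omega_WL(T^n\wedge Y)
\]
is an equivalence.
\end{theorem}
\begin{proof}
By Lemma \ref{lm:invariance}, both sides are invariant under motivic equivalences in $Y$. Replace $Y$ by a sectionwise fibrant model of $LY$. This is a connected space, so it is locally equivalent to its subspace of simplices with all vertices at the base point. We may therefore assume that $Y$ is reduced.

We use the notation of Section \ref{sect:conn}. By Corollary \ref{cor:exact}, it suffices to show that $\alpha_{BG}$ is an equivalence. Its source is connected by Corollary \ref{cor:exact} and \ref{M1}. Its target is connected by Lemma \ref{lm:dim}, because $L(T^n\wedge Y)$ is $(n+1)$-connective.

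Fix $i\geq1$ and consider the commutative square
\[
\begin{array}{ccc}
L\Fr(BG)&\xrightarrow{\ \alpha_{BG}\ }&\Omega_WL(BG)[\cT]\\[2pt]
\downarrow&&\downarrow\\[2pt]
L\Fr(B(G/\gamma_j))&\xrightarrow{\ \ \simeq\ \ }&\Omega_WL(B(G/\gamma_j))[\cT].
\end{array}
\]
The bottom arrow is an equivalence by Lemma \ref{lm:nilpotent}. Choose $j$ as in Theorem \ref{th:conn}, for $r=i+n+2$.

Apply Lemma \ref{lm:trunc} to $\Fr(\gamma_j)\to\Fr(G)\to\Fr(G/\gamma_j)$. It shows that the left arrow is an isomorphism on $\pi_i$.

Apply the same lemma to $\gamma_j[\cT]\to G[\cT]\to(G/\gamma_j)[\cT]$. It shows that the homotopy fibre of $L(BG)[\cT]\to L(B(G/\gamma_j))[\cT]$ is $(r-1)$-connective. By Lemma \ref{lm:dim}, the fibre of the right arrow is $(i+1)$-connective. So the right arrow is also an isomorphism on $\pi_i$.

Hence $\alpha_{BG}$ is an isomorphism on every homotopy sheaf.
\end{proof}

\begin{lemma}\label{lm:nilpotent}
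For every $j$, the map \eqref{eq:alphaTheta} is an equivalence for $\Theta=B(G/\gamma_j)$.
\end{lemma}
\begin{proof}
We use induction on $j$; the case $j=1$ is trivial. The abelian coefficient system $A=\gamma_j/\gamma_{j+1}$ is central in $G/\gamma_{j+1}$. So $BA$ acts freely on $B(G/\gamma_{j+1})$, with quotient $B(G/\gamma_j)$. Replacing this quotient by the Borel construction, we get a homotopy fibre sequence of coefficient systems
\[
B(G/\gamma_{j+1})\to B(G/\gamma_j)\to B^2A .
\]

It remains a fibre sequence, with $2$-connective base, after applying $\Fr$ (Corollary \ref{cor:exact}) or $(-)[\cT]$. By \ref{M3} it remains so after applying $L$, and $\Omega_W$ preserves fibre sequences.

The map $\alpha$ is an equivalence for $B(G/\gamma_j)$ by induction. It is an equivalence for $B^2A$ by Theorem \ref{th:linear} and \ref{M4}. Hence it is an equivalence on the fibres.
\end{proof}

\begin{lemma}\label{lm:trunc}
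Let $1\to N\to H\to Q\to1$ be a sequence of presheaves of simplicial groups that is exact on stalks. If $LBN$ is $r$-connective, then $LBH\to LBQ$ is an isomorphism on $\pi_i$ for $i<r$.
\end{lemma}
\begin{proof}
The space $BH$ is the homotopy quotient of an action of $Q$ on $BN$. So $BH\to BQ$ is the realisation of a simplicial map whose terms are the projections $Q^m\times BN\to Q^m$.

Let $X$ be $\A^1$-local and $(r-1)$-truncated. For unpointed derived mapping spaces we have
\[
\Map(Q^m\times BN,X)\simeq\Map(Q^m\times LBN,X)\simeq\Map(Q^m,X).
\]
Hence $\Map(LBQ,X)\simeq\Map(LBH,X)$. By \ref{M2}, the $(r-1)$-truncations of $LBH$ and $LBQ$ are $\A^1$-local. They corepresent the same functor on such $X$, so they are equivalent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:spheres}]
Put $m=N-n$. The space $Y=T^m\wedge X_+$ is $\A^1$-connected, and the map \eqref{eq:alpha} factors as
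\[
\Fr_n(-,T^m\wedge X_+)\to\iHom(\PP^{\wedge n},T^{N}\wedge X_+)\to\Omega^n_{\PP^1}L(T^N\wedge X_+).
\]
The composite is a motivic equivalence by Theorem \ref{th:main}. The first arrow is one by Lemma \ref{lm:cone}.
\end{proof}

\section{Moving lemma}\label{sect:moving}

It remains to prove Lemmas \ref{lm:move} and \ref{lm:cone}. Both follow from one general position statement. The field $k$ is now any infinite field.

\begin{lemma}\label{lm:generic}
Let $V\to U$ be a morphism of $k$-schemes of finite type with fibres of dimension at most $n$. Let $w_1,\dots,w_e\in\cO(V)$ define a quasi-finite morphism $V\to\A^e_U$, and let $\psi_1,\dots,\psi_n,\delta_1,\dots,\delta_m\in\cO(V)$. Then there are polynomials $q_{il}\in k[w_1,\dots,w_e]$ such that the zero scheme of the functions
\[
f_i=\psi_i+\sum_{l}q_{il}\,\delta_l,\qquad i=1,\dots,n,
\]
is quasi-finite over $U$ outside $Z(\delta_1,\dots,\delta_m)$.
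\end{lemma}
\begin{proof}
Put $d=\dim U$. Let $E$ be the affine space of matrices $(q_{il})$ whose entries have degree at most $d$. Fix a geometric point $u$ of $U$ and an index $l$. Let $V'\subset V_u$ be the open set where $\delta_l\neq0$.

On an irreducible subvariety of $V'$ of positive dimension, one of the $w_\nu$ is not constant. So the polynomials of degree at most $d$ restrict to a space of dimension at least $d+1$ on it.

Fix $i$ and all entries except $q_{il}$. Consider those $q_{il}$ for which $f_i$ vanishes identically on some component of positive dimension of $V'\cap Z(f_1,\dots,f_{i-1})$. By the previous paragraph, they form a finite union of affine subspaces of codimension at least $d+1$.

If no such vanishing occurs for any $i$, then $V'\cap Z(f_1,\dots,f_n)$ is finite. Hence the matrices for which the conclusion fails over $u$ form a subset of $E_u$ of codimension at least $d+1$.

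The pairs $(u,q)$ for which the conclusion fails form a constructible subset of $U\times E$. We have shown that its dimension is less than $\dim E$, so its projection to $E$ is not dense. Since $k$ is infinite, some rational point of $E$ avoids that projection.
\end{proof}

Write $t_0,\dots,t_r$ for the barycentric coordinates on $\Delta^r$ and put $\delta=t_0\cdots t_r$. For an affine scheme $V$, the simplicial abelian group $\cO(V\times\Delta^\bullet)$ is contractible. So functions on the faces of $V\times\Delta^r$ that agree on intersections extend to $V\times\Delta^r$.

\begin{lemma}\label{lm:move}
If $(U,V)\in\cR$ and $V$ is affine, then $\Sing\cT^{\qf}(U,V)\to\Sing\cT^\circ(U,V)$ is a weak equivalence.
\end{lemma}
\begin{proof}
We may assume that $V$ lies over $W^\circ$. Let $M\subset\cO(V\times\Delta^\bullet)^n$ be the simplicial subset of tuples whose zero scheme is quasi-finite over $U\times\Delta^\bullet$. The map in question is obtained from this inclusion by collapsing the same simplicial subset on both sides. So it suffices to show that $M$ is contractible.

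Given a map $\partial\Delta[r]\to M$, extend it to a tuple $\psi\in\cO(V\times\Delta^r)^n$. Apply Lemma \ref{lm:generic} to $V\times\Delta^r\to U\times\Delta^r$, with $m=1$, $\delta_1=\delta$, and generators $w_\nu$ of the $k$-algebra $\cO(V)$.

The resulting tuple $\psi+\delta q$ agrees with $\psi$ on the faces, where its zero scheme is quasi-finite by assumption. Away from the faces it is quasi-finite by the choice of $q$. Thus the map extends to $\Delta[r]\to M$.
\end{proof}

\begin{lemma}\label{lm:cone}
For $X\in\Sm_k$ and $m\geq1$, the map $\Fr_n(-,T^m\wedge X_+)\to\iHom(\PP^{\wedge n},T^{n+m}\wedge X_+)$ is a motivic equivalence.
\end{lemma}
\begin{proof}
Denote the target by $\cF$. By Voevodsky's lemma (\cite{Voe}; see \cite[Appendix A]{EHKSY}), an element of $\cF(U)$ is a tuple $c=(Z,\varphi',\varphi'',g)$, up to shrinking of the neighbourhood. Here $Z\subset\A^n_U$ is closed and finite over $U$. The tuples $\varphi'$ and $\varphi''$ consist of $n$ and $m$ functions on an \'etale neighbourhood of $Z$, with common zero set $Z$. Finally, $g$ is a morphism from that neighbourhood to $X$.

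Let $\cF'\subset\cF$ consist of the tuples for which $Z(\varphi')$ is quasi-finite over $U$ at the points of $Z$. By Lemma \ref{lm:stalk}, the source of our map is identified with $\cF'$.

Let $\mathbb M(U)$ be the additive group of $n\times m$ matrices over $\cO(U)[w_1,\dots,w_n]$, where the $w_\nu$ are the coordinates on $\A^n$. It acts on $\cF(U)$ by
\[
q\cdot(Z,\varphi',\varphi'',g)=(Z,\varphi'+q\varphi'',\varphi'',g).
\]
Put $\cF''=\{(c,q)\in\cF\times\mathbb M: q\cdot c\in\cF'\}$. The map $(c,q)\mapsto(q\cdot c,q)$ identifies $\cF''$ with $\cF'\times\mathbb M$. So the map $\cF'\to\cF''$, $c\mapsto(c,0)$, is an $\A^1$-homotopy equivalence.

It now suffices to show that $\Sing\cF''(U)\to\Sing\cF(U)$ is a trivial Kan fibration for affine $U$. Let $c\in\cF(U\times\Delta^r)$, and suppose that compatible lifts to $\cF''$ are given on the faces. Extend their matrices to some $q\in\mathbb M(U\times\Delta^r)$. Apply Lemma \ref{lm:generic} to the \'etale neighbourhood of $Z$, with $\psi=\varphi'+q\varphi''$ and $\delta_l=\delta\varphi''_l$. Let $q'$ be the resulting matrix.

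Over a point outside the faces, the zero set of $\varphi'+(q+\delta q')\varphi''$ has finitely many points with $\varphi''\neq0$. Its remaining points lie in $Z$, so they are also finite in number. Over the faces nothing has changed. Hence $(c,q+\delta q')$ is the required lift.
\end{proof}

\end{document}
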